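# Multilinear Generators for Logistic Regression in Proportional Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

When the number of covariates $p$ is proportional to the sample size $n$, the logistic maximum likelihood estimator has a bias of constant order, and the known corrections rely on Gaussian or Gaussian-like covariates. To remove this restriction, we propose the *Multilinear Generator Estimator* (MGE). Like the generative sampler of Shin, Wang and Liu, it treats a weighted M-estimator as one function of subgroup weights. We take the function to be multilinear, which makes its coefficients exactly unbiased. For any unknown sub-Gaussian covariate distribution and any coefficient vector of bounded signal strength, we prove that the MGE gives a $\sqrt n$-consistent, asymptotically normal estimator and an asymptotically exact confidence interval for every linear contrast. The result holds for $p\le\kappa_0n$, where $\kappa_0>0$ is a small constant, and requires no sparsity. The estimator is efficient whenever $p=o(n)$ and can be computed in polynomially many operations.

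## 1 Introduction

Suppose that $(x_1,y_1),\dots,(x_n,y_n)$ are i.i.d. copies of a pair $(x,y)\in\mathbb R^p\times\{0,1\}$ obeying the logistic model
$$\mathbb P(y=1\mid x)=\pi(x^\top\beta^*),\qquad \pi(t)=1/(1+e^{-t}).\tag{1}$$
We want a confidence interval for a contrast $v^\top\beta^*$, such as one coefficient, the intercept, or the log-odds at a given covariate value. The distribution of $x$ is unknown. With $\Sigma=\mathbb Exx^\top$ nonsingular, we require only that, for a constant $K$,
$$(\mathbb E|u^\top x|^q)^{1/q}\le K\sqrt q\,(u^\top\Sigma u)^{1/2}\quad(u\in\mathbb R^p,\ q\ge2),\qquad \beta^{*\top}\Sigma\beta^*\le K^2.\tag{2}$$
This allows an intercept, discrete covariates and nonlinear dependence among coordinates. For example, the first inequality holds for any Gaussian mixture whose mixing proportions are bounded below, whatever its means and covariances.

For general covariates, classical theory justifies Wald intervals from the maximum likelihood estimator (MLE) up to $p$ of about $\sqrt n$ (Portnoy, 1988; He and Shao, 2000). A jackknife correction extends the range to about $n^{2/3}$ (Lin et al., 2024). In related functional estimation problems, higher-order corrections reach $p\le n^\alpha$ for any $\alpha<1$ (Koltchinskii, 2022), and $p\log^2n=o(n)$ for linear projection parameters (Chang and Kuchibhotla, 2026).

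When $p/n$ has a positive limit, Sur and Candès (2019) showed that the MLE is inflated by a constant factor, and they corrected it for independent Gaussian covariates. Zhao et al. (2022) allowed an arbitrary Gaussian covariance, and Bellec (2022) gave data-driven adjustments for Gaussian single-index models. The moment estimators of Chen et al. (2024) also rest on Gaussian identities, or on universality conditions under which those identities hold approximately.

Outside this setting, Gaussian universality can fail (Yaakoubi et al., 2026). Louart (2026) proved a central limit theorem for regularized M-estimators with non-Gaussian covariates, but it is centered at the mean of the estimator and leaves the bias in place. Standard resampling is unreliable in this regime (El Karoui and Purdom, 2018; Clarté et al., 2024). Zhao and Candès (2022) proposed a resized bootstrap for general covariates and supported it by simulations. To our knowledge, it has remained open whether any procedure gives valid intervals of length $O(n^{-1/2})$ under (1) and (2) when $p$ is proportional to $n$.

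We show that such a procedure exists when $p/n$ is below a constant. Our construction is related to the *Generative Multi-purpose Sampler* (GMS) of Shin et al. (2020). To save computation, the GMS replaces repeated weighted fits by one generator function of subgroup weights, trained through a loss integrated over the weights. We use its view of the fit as a function of the weights to remove bias. A multilinear generator never multiplies a subgroup by itself, so its coefficients are unbiased for those of a population solution path that ends at the true parameter.

Several other ingredients are borrowed. Estimating Taylor terms by U-statistics is the principle behind higher-order influence functions (Robins et al., 2008; Liu et al., 2017) and the estimators of Kong and Valiant (2018) and Chang and Kuchibhotla (2026). Our recursion over subsets of subgroups is a form of color coding (Alon et al., 1995; Hopkins and Steurer, 2017). The exponential loss for the logistic model appears in boosting (Friedman et al., 2000) and in measurement error models (Huang and Wang, 2001). The main new step is Lemma 1, a variance bound for nonlinear terms whose order grows with $n$. It is what removes all logarithmic factors from the condition on $p$.

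Section 2 constructs the generator, and Section 3 applies it to logistic regression and states the main theorem. Section 4 gives the algorithm, and Section 5 discusses limitations. All proofs are in the Supplementary Materials.

## 2 Multilinear Generator Estimator

### 2.1 The basic construction

Let $z_1,\dots,z_n$ be i.i.d., with $z_i$ containing a covariate vector $x_i$. Let $\ell(t;z)$ be a loss that is an entire function of $t$. The target is a stationary point $\theta^*$ of $L(\theta)=\mathbb E\ell(x^\top\theta;z)$ near the origin. In applications, the origin represents a pilot estimate.

Split the indices into subgroups $I_1,\dots,I_S$ of equal size, and let $L_s(\theta)$ be the average of $\ell(x_i^\top\theta;z_i)$ over $I_s$. For weights $w=(w_1,\dots,w_S)$, define
$$\mathcal L(\theta;w)=\sum_{s=1}^Sw_sL_s(\theta)+\frac12\Big(1-\sum_{s=1}^Sw_s\Big)\theta^\top\theta .$$
For nonnegative weights summing to one, this is the subgroup bootstrap loss. Its gradient is $\theta-\sum_sw_sT_s(\theta)$, where $T_s(\theta)=\theta-\nabla L_s(\theta)$.

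For $A\subset[S]=\{1,\dots,S\}$, write $w_A=\prod_{s\in A}w_s$, and let $[w_A]f$ be the coefficient of $w_A$ in the Taylor series of $f$ at zero. We use generators $G(w)=\sum_{A}g_Aw_A$ with $g_A\in\mathbb R^p$, and the integrative loss
$$\mathcal J(G)=\mathbb E_w\big[\bar w_1\cdots\bar w_S\,\mathcal L(G(w);w)\big]=[w_{[S]}]\,\mathcal L(G(w);w).\tag{3}$$
Here the $w_s$ are independent and uniform on the complex unit circle.

Because of the factor $\bar w_1\cdots\bar w_S$, we seek a stationary point of (3) instead of a minimum. The gradient of $\mathcal J$ in $g_A$ is $[w_{[S]\setminus A}]\nabla\mathcal L(G(w);w)$. Hence $G$ is stationary if and only if
$$g_\emptyset=0,\qquad g_A=\sum_{s\in A}[w_{A\setminus s}]\,T_s(G(w))\quad(A\ne\emptyset).\tag{4}$$
The right side involves only proper subsets of $A$, so there is exactly one stationary point. The MGE is
$$\hat\theta=\sum_{A\subset[S]}\frac{(S-|A|)!}{S!}\,g_A.\tag{5}$$

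### 2.2 Intuitions for the bias and the variance

If every $L_s$ is replaced by $L$, the weighted solution depends only on $t=\sum_sw_s$. It traces a ridge path $\theta(t)$ from $\theta(0)=0$ to $\theta(1)=\theta^*$. The coefficient $g_A$ is linear in each of the independent maps $T_s$, $s\in A$, so its mean is the derivative of this path of order $|A|$ at zero. Thus $\mathbb E\hat\theta$ is the Taylor polynomial of degree $S$ of the path, evaluated at $t=1$. The path is analytic on a disc of radius larger than one, and $S$ of order $\log n$ makes the bias negligible.

The difficulty is the variance. The interaction of $j$ observations is a sum over about $j!$ labeled trees. Bounding the trees one at a time gives a variance contribution of order $n^{-1}(Cjp/n)^{j-1}$, which is useful only if $p\lesssim n/\log n$. We prove the bound $Cn^{-1}(Cp/n)^{j-1}$ for $p\ge\sqrt n$. The proof bounds a generator as a whole, on an auxiliary sample of about $p$ observations, and then reads off one of its coefficients.

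### 2.3 Illustration with least squares

For $\ell(t;z)=(y-t)^2/2$, we have $T_s(\theta)=(\mathrm{Id}-\hat\Sigma_s)\theta+\hat\gamma_s$, where $\hat\Sigma_s$ and $\hat\gamma_s$ are the subgroup averages of $xx^\top$ and $xy$. Then $g_A$ is the sum of
$$(\mathrm{Id}-\hat\Sigma_{s_1})\cdots(\mathrm{Id}-\hat\Sigma_{s_{k-1}})\hat\gamma_{s_k}$$
over all orderings $(s_1,\dots,s_k)$ of $A$, and $\mathbb E\hat\theta=\{\mathrm{Id}-(\mathrm{Id}-\Sigma)^S\}\theta^*$. In this case the MGE is the familiar unbiased estimator of a truncated Neumann series. For a nonquadratic loss, these chains branch into trees.

## 3 Confidence Intervals for Logistic Regression

### 3.1 MGE with an exponential loss

The logistic log-likelihood is not entire, so we replace it by a loss with the same population minimizer. Put $\bar p=\max(p,\sqrt n)$, and reserve $n_0=\lceil\sqrt{n\bar p}\,\rceil$ observations as a pilot sample. From it, compute the MLE $\beta_0$, the second moment matrix $\hat\Sigma_0$, and $\Omega=(2\hat\Sigma_0)^{-1/2}$. If these do not exist, the output may be defined arbitrarily.

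For the other observations, set $\tilde x=\Omega x$ and $\pi_0=\pi(x^\top\beta_0)$, and use
$$\ell(t;z)=2y(1-\pi_0)e^{-t/2}+2(1-y)\pi_0e^{t/2},\qquad t=\tilde x^\top\theta.\tag{6}$$
Under (1), the population minimizer is $\theta^*=\Omega^{-1}(\beta^*-\beta_0)$.

Fix an integer $M\ge2$. Divide the non-pilot observations into $M$ folds of size $n_1=S\lfloor(n-n_0)/(MS)\rfloor$, discarding any remainder. On fold $k$, compute (5) and set $\hat\beta^{(k)}=\beta_0+\Omega\hat\theta^{(k)}$. As in the batch $t$-interval (see Ibragimov and Müller, 2010), define
$$\hat\beta=\frac1M\sum_{k=1}^M\hat\beta^{(k)},\qquad \hat s^2=\frac1{M(M-1)}\sum_{k=1}^M\{v^\top(\hat\beta^{(k)}-\hat\beta)\}^2 .$$

### 3.2 Validity in proportional dimension

Let $\mathcal I=\mathbb E[\pi'(x^\top\beta^*)xx^\top]$ be the Fisher information.

**Theorem 1.** *There are positive constants $\kappa_0,C_1,C$, depending only on $K$ and $M$, with the following property. Consider any sequence of models satisfying (1) and (2) with $p\le\kappa_0n$, any deterministic vectors $v\neq0$, and any integers $S$ with $C_1\log n\le S\le(\log n)^{3/2}$. As $n\to\infty$:*

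*(a) $v^\top(\hat\beta-\beta^*)/\hat s$ converges in law to Student's $t_{M-1}$. Hence the interval $v^\top\hat\beta\pm t_{M-1,1-\alpha/2}\,\hat s$ has coverage tending to $1-\alpha$.*

*(b) There is a function $\sigma_n$ of the pilot sample such that $\sqrt n\,v^\top(\hat\beta-\beta^*)/\sigma_n\Rightarrow N(0,1)$ and $\hat s=O_{\mathbb P}(\sigma_n/\sqrt n)$. With probability tending to one,*
$$\Big|\frac{\sigma_n^2}{v^\top\mathcal I^{-1}v}-1\Big|\le C(\bar p/n)^{1/4}.$$

**Remark.** Since the sequence of models is arbitrary, the coverage is uniform over (2). Part (b) shows that the interval has the classical order of length. It also shows that $v^\top\hat\beta$ attains the information bound throughout the range $p=o(n)$.

## 4 Computational Strategy for the Generator

For the loss (6), $\ell'(t;z)=(\pi_0-y)e^{(1/2-y)t}$. Write $e_{i,A}=[w_A]\exp\{(\frac12-y_i)\tilde x_i^\top G(w)\}$. Differentiating this exponential in $w_{\min A}$ gives a recursion for $e_{i,A}$, which can be run together with (4).

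**Algorithm 1.** The MGE on one fold.

- Set $g_\emptyset=0$ and $e_{i,\emptyset}=1$ for all $i$.
- For each nonempty $A\subset[S]$, in order of increasing size, compute
$$g_A=\sum_{s\in A}\Big\{g_{A\setminus s}+\frac1{|I_s|}\sum_{i\in I_s}(y_i-\pi_{0i})\,e_{i,A\setminus s}\,\tilde x_i\Big\},$$
$$e_{i,A}=\big(\tfrac12-y_i\big)\sum_{B\subset A:\ \min A\in B}(\tilde x_i^\top g_B)\,e_{i,A\setminus B}\quad\text{for all }i.$$
- Return (5).

The algorithm uses $O(np2^S+n3^S)$ arithmetic operations. This is polynomial in $n$ for $S=\lceil C_1\log n\rceil$. The choice $S=\lceil\log n\log\log n\rceil$ needs no knowledge of $K$ and costs $n^{O(\log\log n)}$ operations.

## 5 Conclusion

A multilinear generator of weighted M-estimators gives root-$n$ inference for logistic regression in proportional dimension without a model for the covariates. The underlying result, Theorem 2 below, applies to any loss of exponential type once a sufficiently accurate pilot is available.

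The constant $\kappa_0$ is small, and we have not determined its best value. The Gaussian theory, by contrast, extends to the boundary for existence of the MLE. Condition (2) excludes heavy tails and rare indicator variables. The exponent in the running time depends on $K$ and may be large, and we make no claim about performance at moderate sample sizes.

## References

Alon, N., R. Yuster, and U. Zwick (1995). Color-coding. *J. ACM* 42, 844–856.

Bellec, P. C. (2022). Observable adjustments in single-index models for regularized M-estimators. arXiv preprint.

Chang, W. and A. K. Kuchibhotla (2026). Sharp debiasing for smooth functional estimation in Banach spaces. arXiv preprint.

Chen, X., L. Liu, and R. Mukherjee (2024). Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv preprint.

Clarté, L., A. Vandenbroucque, G. Dalle, B. Loureiro, F. Krzakala, and L. Zdeborová (2024). Analysis of bootstrap and subsampling in high-dimensional regularized regression. arXiv:2402.13622.

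de Jong, P. (1990). A central limit theorem for generalized multilinear forms. *J. Multivariate Anal.* 34, 275–289.

El Karoui, N. and E. Purdom (2018). Can we trust the bootstrap in high-dimensions? The case of linear models. *J. Mach. Learn. Res.* 19.

Finner, H. (1992). A generalization of Hölder's inequality and some probability inequalities. *Ann. Probab.* 20, 1893–1901.

Friedman, J., T. Hastie, and R. Tibshirani (2000). Additive logistic regression: a statistical view of boosting. *Ann. Statist.* 28, 337–407.

He, X. and Q.-M. Shao (2000). On parameters of increasing dimensions. *J. Multivariate Anal.* 73, 120–135.

Hopkins, S. B. and D. Steurer (2017). Efficient Bayesian estimation from few samples: community detection and related problems. In *FOCS*.

Huang, Y. and C. Y. Wang (2001). Consistent functional methods for logistic regression with errors in covariates. *J. Amer. Statist. Assoc.* 96, 1469–1482.

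Ibragimov, R. and U. K. Müller (2010). t-statistic based correlation and heterogeneity robust inference. *J. Bus. Econom. Statist.* 28, 453–468.

Koltchinskii, V. (2022). Estimation of smooth functionals in high-dimensional models: bootstrap chains and Gaussian approximation. *Ann. Statist.* 50.

Kong, W. and G. Valiant (2018). Estimating learnability in the sublinear data regime. In *NeurIPS*.

Lin, L., F. Su, W. Mou, P. Ding, and M. J. Wainwright (2024). When is it worthwhile to jackknife? Breaking the quadratic barrier for Z-estimators. arXiv preprint.

Liu, L., R. Mukherjee, W. K. Newey, and J. M. Robins (2017). Semiparametric efficient empirical higher order influence function estimators. arXiv:1705.07577.

Louart, C. (2026). A central limit theorem for regularized M-estimators. arXiv:2608.15034.

Portnoy, S. (1988). Asymptotic behavior of likelihood methods for exponential families when the number of parameters tends to infinity. *Ann. Statist.* 16, 356–366.

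Robins, J., L. Li, E. Tchetgen, and A. van der Vaart (2008). Higher order influence functions and minimax estimation of nonlinear functionals. *IMS Collections* 2, 335–421.

Shin, M., S. Wang, and J. S. Liu (2020). Generative multi-purpose sampler for weighted M-estimation. arXiv:2006.00767.

Sur, P. and E. J. Candès (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. *Proc. Natl. Acad. Sci.* 116, 14516–14525.

Vershynin, R. (2012). Introduction to the non-asymptotic analysis of random matrices. In *Compressed Sensing*. Cambridge University Press.

Vershynin, R. (2018). *High-Dimensional Probability*. Cambridge University Press.

Yaakoubi, C., C. Louart, M. Tiomoko, and Z. Liao (2026). Characterization of Gaussian universality breakdown in high-dimensional empirical risk minimization. arXiv:2604.03146.

Zhao, Q. and E. J. Candès (2022). An adaptively resized parametric bootstrap for inference in high-dimensional generalized linear models. arXiv:2208.08944.

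Zhao, Q., P. Sur, and E. J. Candès (2022). The asymptotic distribution of the MLE in high-dimensional logistic models: arbitrary covariance. *Bernoulli* 28.

# Supplementary Materials

## A Theoretical Results

### A.1 Conditions and a general theorem

We work in the setting of Section 2.1, with $z\sim P$. The Euclidean and operator norms are written $\|\cdot\|$. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable, or of the length of a random vector. Transposes are never conjugated. Consider the following conditions, with $C_0\ge1$.

**(A1)** $\|u^\top x\|_q\le C_0\sqrt q\,\|u\|$ for all $u\in\mathbb R^p$ and $q\ge2$.

**(A2)** The function $\ell(\cdot;z)$ is entire, real on $\mathbb R$, and satisfies $|\ell(t;z)|\le\Lambda(z)e^{C_0|t|}$. Here $\Lambda\ge1$ and $\|\Lambda\|_q\le\lambda_q<\infty$ for every $q$.

**(A3)** $C_0^{-1}\mathrm{Id}\preceq\nabla^2L(0)\preceq\mathrm{Id}$.

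**(A4)** $\nabla L(\theta^*)=0$ for some $\theta^*\in\mathbb R^p$ with $\|\theta^*\|\le r_0$.

Condition (A1) extends to complex $u$ after doubling the constant. Condition (A2) covers polynomial and exponential losses. The upper bound in (A3) is a normalization, and (A4) says that the pilot lies within a small constant distance of the target. Constants denoted by $C$ may change from line to line. Unless stated otherwise, they depend only on $C_0$ and $(\lambda_q)$.

For a real unit vector $v$, let $H=\nabla^2L(\theta^*)$ and
$$\tau^2=\mathbb E\big[\{v^\top H^{-1}x\,\ell'(x^\top\theta^*;z)\}^2\big].$$

**Theorem 2.** *There are positive constants $r_0,\kappa_1,C_1,C$ such that the following holds under (A1)–(A4). Suppose that $p\le\kappa_1n$, that $S$ divides $n$, and that $C_1\log n\le S\le2(\log n)^{3/2}$. For all $n\ge C$, the estimator (5) satisfies*
$$\|\mathbb E\hat\theta-\theta^*\|\le C/n,\qquad |n\operatorname{Var}(v^\top\hat\theta)-\tau^2|\le C\bar p/n.\tag{7}$$
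*Along any sequence of such problems with $n\to\infty$ and $\tau$ bounded away from zero,*
$$v^\top(\hat\theta-\theta^*)/\{\operatorname{Var}(v^\top\hat\theta)\}^{1/2}\Rightarrow N(0,1).\tag{8}$$

We use a standard matrix bound (Vershynin, 2012, Theorem 5.39 and Remark 5.40). If $X$ has $N$ i.i.d. rows satisfying (A1), then, with probability at least $1-2e^{-u^2}$,
$$\|X^\top X/N-\mathbb Exx^\top\|\le C\max(\delta,\delta^2),\qquad\delta=(\sqrt p+u)/\sqrt N.\tag{9}$$

### A.2 The population path and the Hoeffding decomposition

For $\theta\in\mathbb C^p$ with $\|\theta\|\le1$, put $\Lambda_\theta(z)=\Lambda(z)e^{C_0|x^\top\theta|}$. Each of its moments is bounded uniformly in $\theta$. Cauchy's estimate on a circle of radius $m$ gives
$$|\ell^{(m)}(x^\top\theta;z)|\le e^{C_0m}\Lambda_\theta(z),\qquad m\ge0.\tag{10}$$
By (A1) and (A2), $L$ is entire and can be differentiated under the expectation. Let $T(\theta)=\theta-\nabla L(\theta)$. Hölder's inequality, (A1) and (10) give
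$$\|D^mT(\theta)[u_1,\dots,u_m]\|\le C^mm!\prod_\alpha\|u_\alpha\|,\qquad m\ge2,\quad\|\theta\|\le1.\tag{11}$$

Set $c=1/(4C_0)$ and $R=1+c$. By (A3), $\|DT(0)\|\le1-4c$. By (11), there is a constant $\rho\in(0,1)$ such that $\|DT\|\le1-2c$ on the complex ball of radius $\rho$. Choose
$$r_0=c\rho/8,\qquad\eta_0=c\rho/4,\qquad C_1=1/\log R.$$
Since $T(\theta^*)=\theta^*$, we have $\|T(0)\|\le2r_0$.

For complex $t,\eta$ with $|t|\le R$ and $|\eta|\le\eta_0$, the map $\theta\mapsto\eta v+tT(\theta)$ sends this ball into its interior and has Lipschitz constant at most $1-c$. Its fixed point $\bar\theta=\theta(t,\eta)$ is holomorphic in $(t,\eta)$, with $\theta(0,0)=0$ and $\theta(1,0)=\theta^*$. The matrix $Q=\{\mathrm{Id}-tDT(\bar\theta)\}^{-1}$ has norm at most $1/c$.

Given entire maps $F_1,\dots,F_j$, consider the perturbed equation
$$\theta=\eta v+tT(\theta)+\sum_{a=1}^j\epsilon_aF_a(\theta).\tag{12}$$
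For small $\epsilon$, it has a holomorphic solution $\bar\theta+\xi(\epsilon)$ with $\xi(0)=0$, and
$$\xi=Q\Big\{\Psi(\xi)+\sum_a\epsilon_aF_a(\bar\theta+\xi)\Big\},\qquad\Psi(\xi)=t\sum_{m\ge2}\frac{D^mT(\bar\theta)[\xi,\dots,\xi]}{m!}.\tag{13}$$
The coefficients $\xi_A=[\epsilon_A]\xi$ therefore satisfy
$$\xi_A=Q\Big\{t\sum D^mT(\bar\theta)[\xi_{A_1},\dots,\xi_{A_m}]+\sum_{a\in A}\sum D^mF_a(\bar\theta)[\xi_{A_1},\dots,\xi_{A_m}]\Big\}.\tag{14}$$
The first sum is over partitions of $A$ into $m\ge2$ nonempty parts. The last is over partitions of $A\setminus a$ into $m\ge0$ nonempty parts.

For $\eta=0$, write $\Gamma_t(F_1,\dots,F_j)=\xi_{[j]}$. When there are no arguments, let $\Gamma_t=\theta(t,0)$. By (14), $\Gamma_t$ is symmetric, multilinear in its arguments, and holomorphic in $t$. Comparison with (4) gives $g_A=\Gamma_0(T_s:s\in A)$. Substituting $t=w_1+\dots+w_l$ in (12) gives
$$\partial_t^l\,\Gamma_t(F_1,\dots,F_j)\big|_{t=0}=\Gamma_0(F_1,\dots,F_j,T,\dots,T),$$
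with $l$ copies of $T$.

Let $\Pi_mf$ denote the Taylor polynomial of degree $m$ of $f(t)$ at zero, evaluated at $t=1$. Write $T_s=T+\Delta_s$ and expand (5) by multilinearity. Since $\binom{S-j}{l}(S-j-l)!=(S-j)!/l!$, we obtain
$$\hat\theta=\sum_{B\subset[S]}\frac{(S-|B|)!}{S!}\,\Pi_{S-|B|}\,\Gamma_t(\Delta_s:s\in B).\tag{15}$$

Put $F_z(\theta)=-x\,\ell'(x^\top\theta;z)$, so that $\Delta_s$ is the average of $F_{z_i}-\mathbb EF_z$ over $I_s$. Define
$$\tilde h_j(t)=v^\top\Gamma_t(F_{z_1},\dots,F_{z_j}),\qquad h_j(t)=\prod_{a=1}^j(\mathrm{Id}-\mathbb E_{z_a})\,\tilde h_j(t).$$
The kernel $h_j(t)$ has mean zero in each variable separately.

Let $\mathcal T_j$ be the family of sets of $j$ indices from distinct subgroups. Its size is
$$|\mathcal T_j|=\binom Sj\Big(\frac nS\Big)^j\ge\frac{n^j}{e^jj!}.$$
Equation (15) shows that $\mathbb E\hat\theta=\Pi_S\theta(\cdot,0)$ and
$$v^\top(\hat\theta-\mathbb E\hat\theta)=\sum_{j=1}^SV_j,\qquad V_j=\frac1{j!\,|\mathcal T_j|}\sum_{I\in\mathcal T_j}(\Pi_{S-j}h_j)(z_I).\tag{16}$$
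Terms with different index sets $I$ are orthogonal.

### A.3 Bias and variance

**Lemma 1.** *For large $n$, all $1\le j\le S$ and all $|t|\le R$,*
$$\|h_j(t)\|_2^2\le C^j\,j!\,\bar p^{\,j-1}.$$

*Proof.* Centering is a contraction in $L^2$, so it suffices to bound $\tilde h_j(t)$.

**Step 1: removing the contrast.** Take $F_a=F_{z_a}$ in (12). The matrix $\mathcal A=\mathrm{Id}-tDT-\sum_a\epsilon_aDF_a$, evaluated at the solution, is symmetric because $T$ and the $F_a$ are gradients. We have $\partial_\eta\theta=\mathcal A^{-1}v$ and $\partial_{\epsilon_j}\theta=\mathcal A^{-1}F_j(\theta)$. Hence
$$v^\top\partial_{\epsilon_j}\theta=-\partial_\eta\,\ell(x_j^\top\theta;z_j).$$

Set $\epsilon_j=0$, put $k=j-1$, and rename $z_j$ as $z_0$. Then $\tilde h_j(t)=-\partial_\eta\phi|_{\eta=0}$, where
$$\phi(z_0,\dots,z_k)=[\epsilon_1\cdots\epsilon_k]\ \ell\big(x_0^\top\{\bar\theta+\xi(\epsilon)\};z_0\big).$$
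By Cauchy's formula in $\eta$ and Minkowski's inequality, it is enough to prove
$$\|\phi\|_2^2\le C^{k+1}k!\,\bar p^{\,k}\tag{17}$$
uniformly over $|t|\le R$ and $|\eta|\le\eta_0$. Fix $t$ and $\eta$. The case $k=0$ follows from (10), so let $k\ge1$.

**Step 2: normalizing the loss.** With $T$ held fixed, $\phi$ is linear in each of the functions $\ell(\cdot;z_a)$, $0\le a\le k$. Divide each of them by $\Lambda_{\bar\theta}(z_a)$, and replace $P$ by the probability measure proportional to $\Lambda_{\bar\theta}^2\,dP$. This divides $\|\phi\|_2^2$ by $(\mathbb E\Lambda_{\bar\theta}^2)^{k+1}\le C^{k+1}$.

By Cauchy–Schwarz, (A1) holds under the new measure with a larger constant. We may therefore assume, for the rest of this proof, that $c_m(z)=\ell^{(m)}(x^\top\bar\theta;z)$ satisfies $|c_m(z)|\le C^m$. The objects $T$, $Q$ and $\Psi$ are unchanged.

**Step 3: an auxiliary sample.** Independently of $z_0$, draw $k$ blocks $J_1,\dots,J_k$, each with $d=\lceil\bar p/k\rceil$ i.i.d. observations. Draw independent uniform signs $\chi_i$ as well. The total size $N=kd$ lies in $[\bar p,2\bar p]$. By (9), the covariate matrix $X$ of this sample satisfies
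$$\big\|\,\|X\|/\sqrt N\,\big\|_{2k}\le C.\tag{18}$$

Now solve (13) with $F_a=N^{-1}\sum_{i\in J_a}\chi_iF_{z_i}$ for $a\le k$. Let $\Phi$ be the coefficient of $\epsilon_1\cdots\epsilon_k$ in $\ell(x_0^\top(\bar\theta+\xi);z_0)$. By multilinearity,
$$\Phi=N^{-k}\sum_{i_1\in J_1,\dots,i_k\in J_k}\chi_{i_1}\cdots\chi_{i_k}\,\phi(z_0,z_{i_1},\dots,z_{i_k}).$$
The signs make these terms orthogonal, so $\|\phi\|_2^2=(kN)^k\|\Phi\|_2^2$. Since $k^k\le e^kk!$, inequality (17) will follow from $\|\Phi\|_2\le C^k$.

**Step 4: a modified generator.** For $A\subset[k]$, define a formal power series $\xi^A$ with no constant term by
$$\xi^A=Q\Big\{\Psi(\xi^A)+\sum_{a\in A}\epsilon_aF_a(\bar\theta+\xi^{A\setminus a})\Big\}.\tag{19}$$
Since $\Psi$ starts at degree two, (19) determines $\xi^A$ by induction on $|A|$ and on the degree. The series $\xi^A$ depends only on the blocks in $A$.

We claim that, modulo $\epsilon_1^2,\dots,\epsilon_k^2$, the series $\xi^A$ equals $\xi$ with the variables outside $A$ set to zero. Indeed, modulo $\epsilon_a^2$, we may set $\epsilon_a=0$ inside the argument of $\epsilon_aF_a$. By induction on $|A|$, both series then solve (19) modulo the squares, and that solution is unique degree by degree. Consequently, $\Phi$ is unchanged if $\xi$ is replaced by $\xi^{[k]}$.

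**Step 5: a recursion for moments.** Let $\xi_l^A(\epsilon)$ be the homogeneous part of degree $l$ of $\xi^A$. Define
$$\mu_l=\max_A\ \sup_{|\epsilon_1|=\dots=|\epsilon_k|=1}\|\xi^A_l(\epsilon)\|_{2k/l},\qquad1\le l\le k.$$
By (11) and Hölder's inequality, the part of degree $l$ of $\Psi(\xi^A)$ has $L^{2k/l}$ norm at most
$$\sum_{m\ge2}C^m\sum_{l_1+\dots+l_m=l}\ \prod_\alpha\mu_{l_\alpha}.$$
Here and below, all $l_\alpha$ are positive integers.

The part of degree $l$ of the remaining sum in (19) is a sum, over $m\ge0$ and $l_1+\dots+l_m=l-1$, of the vectors
$$-\frac1{m!\,N}\sum_{a\in A}\sum_{i\in J_a}\epsilon_a\chi_i\,c_{m+1}(z_i)\,x_i\prod_{\alpha=1}^mx_i^\top\xi^{A\setminus a}_{l_\alpha}.$$
Such a vector has length at most
$$\frac{C^{m+1}}{m!}\,\frac{\|X\|}{\sqrt N}\Big(\frac1k\sum_{a\in A}Z_a\Big)^{1/2},\qquad Z_a=\frac1d\sum_{i\in J_a}\prod_{\alpha=1}^m\big|x_i^\top\xi_{l_\alpha}^{A\setminus a}\big|^2.\tag{20}$$

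If $m=0$, then $l=1$ and $Z_a=1$. Otherwise put $r=k/(l-1)$, so that $r>1$ and $rm\le k$. Conditionally on the blocks other than $J_a$,
$$Z_a=\bar U\prod_\alpha\|\xi_{l_\alpha}^{A\setminus a}\|^2,$$
where $\bar U$ is an average of $d$ i.i.d. copies of $U=\prod_\alpha|x^\top u_\alpha|^2$ for fixed unit vectors $u_\alpha$. By (A1), $\|U\|_q\le(Cqm)^m$ for $q\ge1$.

For $r\le2$, this gives $\|\bar U\|_r\le(Cm)^m$. For $r>2$, the Marcinkiewicz–Zygmund inequality gives
$$\|\bar U\|_r\le\mathbb EU+C\sqrt{r/d}\,\|U\|_r\le(Cm)^m+C\sqrt{k/d}\,(Ck)^m.$$
We have $k^m\le(m!)^2e^{2\sqrt k}$. Also, for large $n$,
$$\sqrt{k/d}\;e^{2\sqrt k}\le k\,n^{-1/4}e^{2\sqrt k}\le1,$$
because $k\le2(\log n)^{3/2}$. Thus $\|\bar U\|_r\le C^m(m!)^2$ in both cases.

Removing the conditioning and applying Hölder's inequality yields
$$\|Z_a\|_r\le C^m(m!)^2\prod_\alpha\mu_{l_\alpha}^2.$$
Since $\frac1{2k}+\frac1{2r}=\frac l{2k}$, this bound and (18) show that (20) has $L^{2k/l}$ norm at most $C^{m+1}\prod_\alpha\mu_{l_\alpha}$. Altogether,
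$$\mu_l\le\sum_{m\ge2}C^m\sum_{l_1+\dots+l_m=l}\ \prod_\alpha\mu_{l_\alpha}+\sum_{m\ge0}C^{m+1}\sum_{l_1+\dots+l_m=l-1}\ \prod_\alpha\mu_{l_\alpha}.$$

By induction, $\mu_l$ is at most the coefficient of $s^l$ in the solution of
$$\psi=\frac{(C\psi)^2+Cs}{1-C\psi},\qquad\psi(0)=0.$$
This solution is analytic near zero by the implicit function theorem, and it does not depend on $k$, $p$ or $n$. Hence $\mu_l\le C^l$ for a new constant $C$.

**Step 6: extracting the coefficient.** The part of degree $k$ of $\ell(x_0^\top(\bar\theta+\xi^{[k]});z_0)$ is
$$\sum_{m\ge1}\frac{c_m(z_0)}{m!}\sum_{l_1+\dots+l_m=k}\ \prod_\alpha x_0^\top\xi^{[k]}_{l_\alpha}(\epsilon).$$
It has $2^{k-1}$ terms. Since $z_0$ is independent of the auxiliary sample, at each point of the unit torus every term has $L^2$ norm at most $C^m\prod_\alpha\mu_{l_\alpha}\le C^k$. The coefficient $\Phi$ is the average over the torus of this polynomial times $\bar\epsilon_1\cdots\bar\epsilon_k$. Therefore $\|\Phi\|_2\le C^k$. ∎

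*Proof of (7).* The Taylor coefficient of order $l$ of $\theta(t,0)$ has norm at most $\rho R^{-l}$. Hence $\|\mathbb E\hat\theta-\theta^*\|\le CR^{-S}\le C/n$.

Likewise, Cauchy's formula and Minkowski's inequality give, for every $m\ge0$,
$$\|\Pi_mh_j-h_j(1)\|_2\le CR^{-m}\sup_{|t|\le R}\|h_j(t)\|_2.\tag{21}$$
By (16), (21) and Lemma 1,
$$n\operatorname{Var}V_j=\frac{n\,\|\Pi_{S-j}h_j\|_2^2}{(j!)^2\,|\mathcal T_j|}\le C\,(C\bar p/n)^{j-1}.\tag{22}$$
Choose $\kappa_1$ so that $C\bar p/n\le1/2$ for large $n$. The terms with $j\ge2$ then sum to $O(\bar p/n)$.

At $(t,\eta)=(1,0)$ we have $Q=H^{-1}$, so $h_1(1)=-v^\top H^{-1}x\,\ell'(x^\top\theta^*;z)$. By (21), $n\operatorname{Var}V_1=\tau^2+O(1/n)$. ∎

### A.4 Asymptotic normality

In this subsection $(t,\eta)=(1,0)$, and all quantities are real. Constants may also depend on the fixed order $j$ and the moment index $q$. We write $h_j$ for $h_j(1)$.

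**Lemma 2.** *For every $q\ge2$, we have $\|h_j\|_q\le Cp^{(j-1)/2}$. Moreover, split the $j$ variables into two nonempty sides, and let $f$ and $g$ be functions of the first and second side, respectively. Then*
$$|\mathbb E[h_jfg]|\le Cp^{(j-2)/2}\|f\|_2\|g\|_2 .$$

*Proof.* Centering increases an $L^q$ norm by a factor of at most $2^j$. In $\mathbb E[h_jfg]$, it can be moved onto $f$ and $g$ without increasing their norms. So it suffices to treat $\tilde h_j=v^\top\xi_{[j]}$.

By (14), $\xi_{[j]}$ is a sum of a bounded number of vectors $Y$ built recursively by two rules:
$$\text{(P)}\quad Y=Q\,D^mT(\theta^*)[Y_1,\dots,Y_m],\qquad m\ge2;$$
$$\text{(D)}\quad Y=-\ell^{(m+1)}(x_i^\top\theta^*;z_i)\,Qx_i\prod_{\alpha=1}^mx_i^\top Y_\alpha,\qquad m\ge0.$$
The children $Y_\alpha$ use disjoint sets of observations, which in (D) exclude $z_i$. Let $|Y|$ be the number of observations used by $Y$.

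We first show by induction that, for deterministic unit vectors $u$,
$$\|u^\top Y\|_q\le Cp^{(|Y|-1)/2},\qquad\|Y\|_q\le Cp^{|Y|/2}.\tag{23}$$
The second bound follows from the first by summing over coordinates. Under (D), the $L^q$ norm of $u^\top Y$ given the children is at most $C\prod_\alpha\|Y_\alpha\|$, by (A1) and (10). Under (P), condition on $Y_2,\dots,Y_m$ and write $u^\top Y=u'^\top Y_1$, where $\|u'\|\le C\prod_{\alpha\ge2}\|Y_\alpha\|$. In both cases, independence and the induction hypothesis give (23).

Next we prove, again by induction, that
$$|\mathbb E[u^\top Yfg]|\le Cp^{(|Y|-2)/2}\|f\|_2\|g\|_2\tag{24}$$
whenever $Y$ uses observations on both sides. In each case below we condition on some observations, and write $\bar f,\bar g$ for the conditional $L^2$ norms of $f,g$. These depend on different sides, so $\|\bar f\bar g\|_2=\|f\|_2\|g\|_2$.

*Case 1: a child, say $Y_1$, uses both sides.* Condition on all observations outside $Y_1$. Under either rule, $u^\top Y=u'^\top Y_1$, where $u'$ depends only on those observations and $\|u'\|_2\le Cp^{(|Y|-|Y_1|)/2}$. For (D), this uses $\|x_i\|_q\le C\sqrt p$. By induction, the conditional expectation has absolute value at most
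$$C\|u'\|\,p^{(|Y_1|-2)/2}\,\bar f\bar g.$$

*Case 2: rule (P), with each child on one side.* We may suppose that $Y_1$ is on the first side and $Y_2$ on the second. Condition on the observations of the other children. Then $u^\top Y=Y_1^\top BY_2$ for a matrix with $\|B\|\le C\prod_{\alpha\ge3}\|Y_\alpha\|$. By (23), the conditional mean of $fY_1$ has length at most $Cp^{(|Y_1|-1)/2}\bar f$, and similarly for $gY_2$. The conditional expectation factorizes and has absolute value at most
$$C\|B\|\,p^{(|Y_1|+|Y_2|-2)/2}\,\bar f\bar g.$$

*Case 3: rule (D), with each child on one side.* We may suppose that $z_i$ is on the first side and $Y_1$ on the second. Condition on the observations of $Y_2,\dots,Y_m$. Write $u^\top Y=Y'^\top Y_1$, where $Y'$ is now a function of $z_i$ alone. Its projection on any unit vector has conditional $L^2$ norm at most $C\prod_{\alpha\ge2}\|Y_\alpha\|$. Factorizing as in Case 2 gives the bound
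$$C\prod_{\alpha\ge2}\|Y_\alpha\|\ p^{(|Y_1|-1)/2}\,\bar f\bar g.$$

In each case, Cauchy–Schwarz and (23) give (24). ∎

*Proof of (8).* Fix $j_0$, put $f_j=n^{-(j-1)/2}h_j$, and define
$$W=\sum_{I\subset[n],\ 1\le|I|\le j_0}n^{-|I|/2}f_{|I|}(z_I).$$
For fixed $j$, we have $|\mathcal T_j|\sim\binom nj\sim n^j/j!$, because $S\to\infty$. Orthogonality, (21) and Lemma 1 therefore give
$$\Big\|\sqrt n\sum_{j\le j_0}V_j-W\Big\|_2\to0.$$

We show that $W$ is asymptotically normal by a moment argument of the kind familiar from de Jong (1990). Since $p\le n$, Lemma 2 shows that every moment of $f_j$ is bounded. It also shows that, across any nontrivial split of its variables, $f_j$ defines an integral operator of norm $O(n^{-1/2})$.

Expand $\mathbb EW^q$ over tuples $(I_1,\dots,I_q)$, and fix $\nu=\sum_a|I_a|$. Each tuple carries the factor $n^{-\nu/2}$. A term vanishes if some index occurs only once. Tuples with fewer than $\nu/2$ distinct indices contribute $O(n^{-1/2})$ in total. In each of the remaining $O(n^{\nu/2})$ tuples, every index occurs exactly twice.

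Suppose that two unequal sets in such a tuple intersect. Their intersection is a proper subset of at least one of them. Integrating out the common variables thus replaces their two kernels by one function of $L^2$ norm $O(n^{-1/2})$. Every remaining variable occurs in exactly two factors. The expectation of such a product is at most the product of the $L^2$ norms in absolute value, by repeated Cauchy–Schwarz (Finner, 1992). These tuples also contribute $O(n^{-1/2})$.

What remains are tuples made of disjoint pairs of equal sets. They contribute $(q-1)!!\,(\mathbb EW^2)^{q/2}+o(1)$ for even $q$, and nothing for odd $q$. Since $\mathbb EW^2$ is bounded above and is at least $\tau^2$, the method of moments gives $W/\|W\|_2\Rightarrow N(0,1)$.

By (22), $n\sum_{j>j_0}\operatorname{Var}V_j\le C2^{-j_0}$. Letting $j_0\to\infty$ and using the bias bound in (7) proves (8). ∎

## B Details for Logistic Regression

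This section proves Theorem 1. Constants depend only on $K$ and $M$.

**The pilot.** The MLE is equivariant under linear changes of coordinates, so in analyzing the pilot we may take $\Sigma=\mathrm{Id}$. For a unit vector $u$ and $\|\beta\|\le K+1$, condition (2) and Cauchy–Schwarz give
$$\mathbb E\big[(u^\top x)^2\,1\{|x^\top\beta|>b\}\big]\le1/2$$
for a large constant $b$. Hence
$$\mathbb E[\pi'(x^\top\beta)xx^\top]\succeq c_1\mathrm{Id},\qquad c_1=\pi'(b)/2.\tag{25}$$

The negative log-likelihood $\log(1+e^t)-yt$ is 1-Lipschitz in $t$. Its centered average $Z(\beta)$ over the pilot sample therefore has sub-Gaussian increments with parameter $C\|\beta-\beta'\|/\sqrt{n_0}$. For fixed $r$, Dudley's tail bound (Vershynin, 2018, Theorem 8.1.6) gives
$$\sup_{\|\beta-\beta^*\|\le r}|Z(\beta)-Z(\beta^*)|\le Cr\sqrt{\bar p/n_0}$$
with probability at least $1-2e^{-\bar p}$.

Take $r$ to be a sufficiently large multiple of $\sqrt{\bar p/n_0}$. For small $\kappa_0$ and large $n$, we have $r\le1$. By (25), the population excess loss is at least $c_1r^2/2$ on the sphere of radius $r$ about $\beta^*$. The empirical loss on this sphere then exceeds its value at $\beta^*$, and convexity places the MLE inside.

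Combining this with (9) and returning to the original coordinates, we have, with probability tending to one,
$$\tfrac12\Sigma\preceq\hat\Sigma_0\preceq2\Sigma,\qquad\|\Sigma^{1/2}(\beta_0-\beta^*)\|\le C(\bar p/n)^{1/4}.\tag{26}$$

**The conditions of Theorem 2.** Condition on a pilot sample satisfying (26). Then $\frac14\mathrm{Id}\preceq\mathbb E\tilde x\tilde x^\top\preceq\mathrm{Id}$, so (A1) holds for $\tilde x$. The loss (6) is bounded in modulus by $2e^{|t|/2}$, which gives (A2).

Write $\pi_*=\pi(x^\top\beta^*)$, $\omega_*=\pi_*(1-\pi_*)$ and $\omega_0=\pi_0(1-\pi_0)$. We have
$$\mathbb E[\ell''(0;z)\mid x]=\tfrac12\{\pi_*(1-\pi_0)+(1-\pi_*)\pi_0\}\in[\omega_*/2,\,1/2].$$
Together with (25), this gives (A3).

At $t^*=\tilde x^\top\theta^*$, we have $e^{t^*}=\pi_*(1-\pi_0)/\{(1-\pi_*)\pi_0\}$. Substitution in (6) yields
$$\mathbb E[\ell'(t^*;z)\mid x]=0,\qquad\mathbb E[\ell''(t^*;z)\mid x]=\sqrt{\omega_*\omega_0},\qquad\mathbb E[\ell'(t^*;z)^2\mid x]=\omega_0.\tag{27}$$
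By (26), $\|\theta^*\|\le C(\bar p/n)^{1/4}$, so (A4) holds if $\kappa_0$ is small. The requirements on $p$ and $S$ also hold for the fold size $n_1$, since
$$Mn_1=n\{1-O(\sqrt{\bar p/n})\}.$$

**The limit.** Let $\tilde v=\Omega v/\|\Omega v\|$ and $\tilde{\mathcal I}=\Omega\mathcal I\Omega$. The eigenvalues of $\tilde{\mathcal I}$ are bounded above and away from zero. The function $\sqrt{\pi'(t)}$ is bounded and Lipschitz. Hence (27) and (A1) show that both $H$ and $\mathbb E[\ell'(t^*;z)^2\tilde x\tilde x^\top]$ lie within $C\|\theta^*\|$ of $\tilde{\mathcal I}$ in operator norm. For the contrast $\tilde v$, this gives
$$\tau^2=\tilde v^\top\tilde{\mathcal I}^{-1}\tilde v\,\{1+O((\bar p/n)^{1/4})\}.$$
In particular, $\tau$ is bounded away from zero when $\kappa_0$ is small.

On the event (26), define $\sigma_n^2=n\operatorname{Var}(v^\top\hat\beta\mid\text{pilot})$, and otherwise set $\sigma_n=1$. Since $\|\Omega v\|^2\,\tilde v^\top\tilde{\mathcal I}^{-1}\tilde v=v^\top\mathcal I^{-1}v$, the variance bound in (7) gives the inequality in part (b).

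Given the pilot, the $M$ fold estimates are i.i.d. The limit (8) holds along every sequence of pilot samples satisfying (26), and therefore uniformly over such samples. It follows that
$$\Big(\frac{\sqrt n\;v^\top(\hat\beta^{(k)}-\beta^*)}{\sqrt M\,\sigma_n}\Big)_{k=1}^M\Rightarrow N(0,\mathrm{Id}).$$
The continuous mapping theorem now gives part (a) and the remaining assertions of part (b). ∎
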